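# Flat initial data as a square root: random polymers, the KPZ equation, and ASEP

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that in several models of the Kardar–Parisi–Zhang (KPZ) class the one-point law for flat initial data is an exact square root of a law of stationary type, at every finite time. The source of this is a quadratic identity at the $q$-Whittaker level, which turns a product of two Pfaffians into one determinant. It has three applications.

1. The squared average of two independent flat solutions of the stochastic heat equation at time $t$ is distributed as one solution at time $2t$ with two-sided Brownian initial data.
2. The same holds for the log-Gamma polymer of any size, with inhomogeneous parameters.
3. For ASEP and the stochastic six-vertex model with flat initial data, the law of the height function is given by explicit Fredholm determinants.

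## 1. Introduction

### 1.1. Overview

The $q$-randomized Robinson–Schensted–Knuth (RSK) correspondences of Matveev and Petrov [MP] transform an array of independent random variables into a field of partitions governed by $q$-Whittaker processes [BC]. As $q\nearrow1$, the first rows of these partitions become partition functions of the log-Gamma polymer [Se], [COSZ]. This mechanism and its relatives lie behind the exact one-point laws of the KPZ equation with narrow wedge [ACQ] and two-sided Brownian [BCFV] initial data.

Flat initial data does not fit this scheme, because it requires a sum over the endpoints of the polymer. Calabrese and Le Doussal [CLD] treated it by the non-rigorous replica method. Bisi and Zygouras [BZ] expressed the point-to-line log-Gamma polymer through orthogonal Whittaker functions. For flat ASEP, Ortmann, Quastel and Remenik [OQR] found a Pfaffian formula for the expectation of an unbounded test function, and analyzed it formally. The long-time limit of flat ASEP was later obtained by other methods, see [ACH].

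Two limiting regimes suggest a link between flat and Brownian data. At zero temperature, the square of the GOE Tracy–Widom distribution is the limit law for one-sided Brownian data [BR]; see also the superposition identities of [FR]. At short times, the large deviation functions for flat and two-sided Brownian data agree after rescaling [SM], [KLD].

In the present paper we prove an exact identity that interpolates between these two regimes.

### 1.2. Two identities in distribution

Consider the stochastic heat equation $\partial_t\mathcal Z=\frac12\partial_x^2\mathcal Z+\mathcal Z\xi$, where $\xi$ is space-time white noise. Its logarithm solves the KPZ equation. Let $\mathcal Z,\mathcal Z'$ be independent solutions with initial data $1$. Let $\mathcal Z^{\rm Br}$ be the solution with
$$\mathcal Z^{\rm Br}(0,x)=\exp\big(\mathcal B(x)-\tfrac12\max(x,0)\big),$$
where $\mathcal B$ is a two-sided standard Brownian motion independent of the noise.

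**Theorem 1.1.** *For every $t>0$,*
$$\Big(\frac{\mathcal Z(t,0)+\mathcal Z'(t,0)}2\Big)^2\ \overset{d}{=}\ \mathcal Z^{\rm Br}(2t,0).$$

This is the continuum limit of a lattice statement. Write $\mathrm{Gamma}^{-1}(\theta)$ for the law of the reciprocal of a Gamma variable with shape $\theta$. Fix $N\ge1$ and $\alpha_1,\dots,\alpha_N>0$. In each of the following models the vertex weights are independent, and the partition function is the sum over up/right paths of the product of the weights along the path.

- $Z_N^{\rm flat}$: paths go from $(1,1)$ to the line $i+j=N+1$, and $W_{ij}\sim\mathrm{Gamma}^{-1}(\alpha_i+\alpha_{N+1-j})$.
- $Z_N^{\rm Br}$: paths go from $(0,0)$ to $(N,N)$. Here $W_{00}=1$, and for $i,j\ge1$,
$$W_{ij}\sim\mathrm{Gamma}^{-1}(\alpha_i+\alpha_j),\quad W_{i0}\sim\mathrm{Gamma}^{-1}(\alpha_i+\tfrac12),\quad W_{0j}\sim\mathrm{Gamma}^{-1}(\alpha_j).$$

**Theorem 1.2.** *If $Z,Z'$ are independent copies of $Z^{\rm flat}_N$, then $(Z+Z')^2\overset d=Z_N^{\rm Br}$.*

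For $N=1$ this amounts to the duplication formula for the Gamma function. Let us list three consequences.

- Replace $\alpha_i$ by $\epsilon\alpha_i$ and let $\epsilon\to0$. Then twice the maximum of two independent point-to-line last passage times is distributed as a point-to-point time in an $(N+1)\times N$ rectangle. This is the zero-temperature relation mentioned above.
- Tail estimates pass in both directions. For all $t,s>0$,
$$\mathbb P(\mathcal Z(t,0)\le s)^2\le\mathbb P(\mathcal Z^{\rm Br}(2t,0)\le s^2)\le\mathbb P(\mathcal Z(t,0)\le2s)^2.$$
- The Fredholm determinant of [BCFV, §2] computes a transform involving the Bessel function $K_\theta$, where $\theta$ is the difference of the two Brownian drifts. In our case $\theta=\frac12$, and $K_{1/2}$ is elementary. That determinant therefore becomes the square of the Laplace transform of $\mathcal Z(t,0)$.

### 1.3. ASEP with flat initial data

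Fix $0<q<1$. The ASEP height function $\mathsf h(t,x)$, $x\in\mathbb Z$, has increments $\pm1$ in $x$. Each local minimum increases by $2$ at rate $1$, and each local maximum decreases by $2$ at rate $q$. Flat initial data means $\mathsf h(0,x)=0$ for even $x$ and $\mathsf h(0,x)=-1$ for odd $x$.

For $k\in\mathbb Z$ put $\mathsf e(k)=(q^{k+1};q)_\infty$. It vanishes for $k<0$ and increases to $1$. For $\zeta>0$ and $H\in\mathbb Z$ put
$$\Xi_\zeta(H)=\frac{\sum_{\ell\in H+2\mathbb Z}\zeta^{\ell/2}q^{\ell(\ell-2)/4}\,\mathsf e\big(\frac{H+\ell}2\big)}{\sum_{\ell\in H+2\mathbb Z}\zeta^{\ell/2}q^{\ell(\ell-2)/4}}\in(0,1).$$
This is a smoothed indicator of $\{H\ge\log_q\zeta\}$. Next, let
$$F(y)=e^{(q-1)t\frac{1+y}{1-y}}\,\frac{(-y;q)_\infty(1/y;q)_\infty}{(q/y^2;q^2)_\infty}.\tag{1.1}$$
With $q^{1/2}<r<1<R<1/q$, define
$$\mathsf f(k)=\oint_{|z|=r}\frac{F(z)\,dz}{2\pi\mathbf i z^{k+1}},\qquad
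\mathsf g(k)=\oint_{|w|=R}\frac{dw}{2\pi\mathbf i w^{k+1}F(w)}+\frac{(q;q^2)_\infty}{(q^2;q^2)_\infty}\,\frac{(-1)^x+(-1)^k}{2},$$
$$K_\zeta(i,j)=\sum_{n\in\mathbb Z}\frac{\mathsf f(n-i)\,\mathsf g(j-n)}{1+\zeta q^{-n}},\qquad i,j\ge1.\tag{1.2}$$

**Theorem 1.3.** *Let $\mathcal G(\zeta)=\mathbb E\,\Xi_\zeta(\mathsf h(t,x))$ for ASEP with flat initial data. For all $t\ge0$, $x\in\mathbb Z$ and $\zeta>0$,*
$$\mathcal G(\zeta)\,\mathcal G(q\zeta)=\det(1-K_\zeta),\qquad
\mathcal G(\zeta)=\prod_{k\ge0}\frac{\det(1-K_{q^{-2k-1}\zeta})}{\det(1-K_{q^{-2k-2}\zeta})}.$$
*The function $\mathcal G$ determines the law of $\mathsf h(t,x)$.*

Theorem 5.2 gives the same formula for the stochastic six-vertex model.

### 1.4. Method and related work

We write the flat law as a matrix element of a product of Pieri operators. A reflection argument converts this into a Hall–Littlewood integral of type $C$. The generating function of these integrals is a Pfaffian. The central observation, Theorem 3.3, is that the product of this Pfaffian with its own $q$-shift is a determinant of type $A$ with four additional parameters $\pm1,\pm q^{1/2}$. The two positive parameters create the Brownian boundary, and the two negative ones disappear as $q\nearrow1$.

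Several ingredients have precedents.

- Hall–Littlewood polynomials of type $BC$ diagonalize $q$-bosons on a half-line [vDE], and appear in bounded Littlewood identities [RW].
- Smoothing by a discrete Gaussian, and the resulting determinants and Pfaffians, come from [Bo] and [IMS]. Torus integrals are used for this purpose in [He], [HW]. Lemmas 3.4 and 5.1 are versions of results in these papers, and we include short proofs.
- The passage from $q$-boson exchange relations to the six-vertex model follows the idea of [BBW].
- Identities in distribution of a different kind, between half-space and full-space polymers, appear in [BLD].

**Remark 1.4.** All our results concern one-point laws. We do not have a pathwise coupling behind Theorems 1.1 and 1.2. We also have not matched our formulas term by term with those of [CLD] and [OQR].

### 1.5. Outline

In §2 we collect background. In §3 we prove the quadratic identity, and in §4 we connect it to the $q$-randomized RSK and to the six-vertex model. Theorem 1.3 is proved in §5, and Theorems 1.1 and 1.2 in §6.

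## 2. Symmetric functions and the $q$-randomized RSK

In this section we fix notation and state the known results that we use. The symbol $\oint$ without a differential denotes the average over a torus, which is the unit torus unless stated otherwise.

### 2.1. $q$-Whittaker and Hall–Littlewood polynomials

The facts below are in [M, Ch. III, VI]. The $q$-Whittaker polynomials $P_{\lambda/\mu}$ have nonnegative coefficients, and
$$Q_{\lambda/\mu}=\frac{\mathsf b_\lambda}{\mathsf b_\mu}P_{\lambda/\mu},\qquad\mathsf b_\lambda=\prod_{i\ge1}\frac1{(q;q)_{\lambda_i-\lambda_{i+1}}},\qquad
\sum_\lambda P_\lambda(a)Q_\lambda(b)=\Pi(a;b):=\prod_{i,j}\frac1{(a_ib_j;q)_\infty}.$$
For complex lists $a,b$ with $|a_ib_j|<1$, put
$$\mathsf P(m\mid a;b)=\frac1{\Pi(a;b)}\sum_\lambda P_\lambda(a)Q_\lambda(b)\,\mathsf e(m-\lambda_1).\tag{2.1}$$
This vanishes for $m<0$ and tends to $1$ as $m\to\infty$.

Let $s(y,z)=\frac{y-qz}{y-z}$. For a symmetric function $\psi$ of $m-1$ variables and a function $r$ of one variable, define
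$$(\psi\star r)(y_1,\dots,y_m)=\sum_{j=1}^m r(y_j)\,\psi(y_1,\dots,\widehat{y_j},\dots,y_m)\prod_{k\ne j}s(y_k,y_j).$$
The poles at $y_j=y_k$ cancel. The iterate $\psi\star r\star r'$ depends on $r,r'$ only through $r\star r'$. If $M_g$ denotes multiplication by $\prod_jg(y_j)$, then $M_g(\psi\star r)=(M_g\psi)\star(gr)$.

For integers $\kappa_1\ge\dots\ge\kappa_m$, the Hall–Littlewood Laurent polynomial $R_\kappa$ with parameter $q$ is a multiple of $y^{\kappa_1}\star\dots\star y^{\kappa_m}$. These polynomials are orthogonal for
$$\langle\phi,\psi\rangle=\frac1{m!(1-q)^m}\oint\phi(y)\psi(1/y)\Delta(y),\qquad\Delta(y)=\prod_{j\ne k}\frac{1-y_j/y_k}{1-qy_j/y_k}.$$
For a partition $\lambda$ with $\lambda_1\le m$, write $H_\lambda=R_{\lambda'}$. Then
$$\langle H_\lambda,H_\lambda\rangle=\frac{\mathsf b_\lambda}{(q;q)_{m-\lambda_1}},\qquad M_{1+xy}H_\mu=\sum_{\lambda_1\le m}P_{\lambda/\mu}(x)H_\lambda.\tag{2.2}$$

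### 2.2. The $q$-randomized RSK field

Take positive parameters $x_i,x'_j$ with $x_ix_j'<1$. The row insertion dynamics of [MP] builds random partitions $\lambda(i,j)$, $i,j\ge0$, which are empty on the axes. Given $\kappa=\lambda(i-1,j-1)$, $\lambda=\lambda(i-1,j)$ and $\mu=\lambda(i,j-1)$, it samples $\nu=\lambda(i,j)$ from a kernel $\mathscr U$. By [MP, Theorems 2.13 and 6.4],
$$\sum_\kappa P_{\lambda/\kappa}(x_j')Q_{\mu/\kappa}(x_i)\,\mathscr U(\nu\mid\kappa,\lambda,\mu)=(x_ix'_j;q)_\infty P_{\nu/\mu}(x'_j)Q_{\nu/\lambda}(x_i).$$
Adding cells one at a time, we obtain the joint law of the field along any down-right path between the axes. It has a factor $Q(x_i)$ for each horizontal step, a factor $P(x'_j)$ for each vertical step, and a factor $(x_ix'_j;q)_\infty$ for each cell under the path.

Now let $q=e^{-\epsilon}$, $x_i=q^{\theta_i}$ and $x_j'=q^{\theta'_j}$, with $\theta_i+\theta'_j>0$. By [MP, Theorem 8.7], as $\epsilon\to0$,
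$$\epsilon^{\,i+j-1}q^{-\lambda_1(i,j)}\longrightarrow Z(i,j)\quad\text{jointly in distribution}.\tag{2.3}$$
Here $Z(i,j)$ is the partition function from $(1,1)$ to $(i,j)$ with weights $\mathrm{Gamma}^{-1}(\theta_i+\theta'_j)$. We will combine this with the elementary limit
$$\mathsf e(k)\to e^{-v}\qquad\text{if }q^k/\epsilon\to v\in[0,\infty).\tag{2.4}$$

## 3. The square root identity

In this section we introduce integrals of type $C$ and compute the product of two of their generating functions.

### 3.1. Reflection

For $0\le\beta<1$ put
$$w_\beta(y)=\prod_j\frac{1-y_j^2}{1-\beta y_j}\prod_{j<k}\frac{1-y_jy_k}{1-qy_jy_k},\qquad I_\beta(\phi)=\langle\phi w_\beta,1\rangle.$$
A symmetric function is called *invariant* if it is also unchanged under each inversion $y_j\to1/y_j$. For $f(y)=f(1/y)$ holomorphic near the unit circle, define
$$Z_m[f]=2^{-m}\Big\langle w_0(y)\,w_0(1/y)\prod_jf(y_j),\,1\Big\rangle.$$

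**Lemma 3.1.** *For functions holomorphic near the unit torus, the following hold.*

*(a) If $\phi$ is symmetric and holomorphic near the closed unit polydisc, then $I_\beta(\phi)=\phi(0)/(q;q)_m$.*

*(b) If $G$ is invariant and $\psi$ is symmetric, then $I_\beta\big(G\cdot(\psi\star\frac1{y-\beta})\big)=0$.*

*(c) $I_\beta\big(\prod_jf(y_j)\big)=Z_m\big[f/((1-\beta y)(1-\beta/y))\big]$.*

*Proof.* (a) Since $\Delta$ is homogeneous of degree zero, only the constant term of $\phi w_\beta$ contributes. Moreover, $\langle1,1\rangle=1/(q;q)_m$ by (2.2).

(b) By symmetry it suffices to treat the term $j=m$ of the $\star$-product. Apart from $G$, the integrand depends on $y_m$ through
$$\frac{1/y_m-y_m}{(1-\beta y_m)(1-\beta/y_m)}\prod_{k<m}\frac{(1-y_ky_m)(1-y_k/y_m)}{(1-qy_ky_m)(1-qy_k/y_m)}.$$
This changes sign under $y_m\to1/y_m$, so the integral vanishes.

(c) The function $\Delta(y)w_\beta(y)w_\beta(1/y)$ is invariant. Averaging over the $2^m$ inversions, we see that it suffices to prove
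$$\Sigma(y):=\sum_{\varepsilon\in\{\pm1\}^m}\frac1{w_\beta(y_1^{\varepsilon_1},\dots,y_m^{\varepsilon_m})}=1.$$
The possible poles of $\Sigma$ are simple and lie on $y_j=\pm1$ or $y_j=y_k^{\pm1}$. Each of these hypersurfaces is fixed by a reflection that preserves $\Sigma$, so the poles are absent. Also, $\Sigma$ stays bounded as any one variable tends to $0$ or $\infty$. Hence it is constant. In the limit $y_1\ll\dots\ll y_m\ll1$ the term without inversions tends to $1$, and the other terms tend to $0$. ∎

**Corollary 3.2.** *Let $\mathsf T_1,\dots,\mathsf T_N$ act on a space of symmetric functions that contains $1$ and whose elements are holomorphic near the closed unit polydisc. Suppose that $f_i(y)=f_i(1/y)$, and that $\mathsf T_i\phi-M_{f_i}\phi$ always has the form $\psi\star\frac1{y-\beta}$. Then*
$$\frac{(\mathsf T_N\cdots\mathsf T_11)(0)}{(q;q)_m}=Z_m\Big[\frac{f_1\cdots f_N}{(1-\beta y)(1-\beta/y)}\Big].$$

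*Proof.* Write the left side as $I_\beta(\mathsf T_N\cdots\mathsf T_11)$ by (a). Use (b) to replace $\mathsf T_N,\dots,\mathsf T_1$ in turn by $M_{f_N},\dots,M_{f_1}$. Then apply (c). ∎

### 3.2. Two Pfaffians and one determinant

On $\ell^2(\mathbb Z_{\ge0})$ let $\mathsf Q=\operatorname{diag}(q^n)$ and $Se_n=e_{n+1}$. Let $T(h)=(h_{i-j})$ be the Toeplitz operator with symbol $h=\sum h_ky^k$. Put
$$\Phi(\zeta)=\sum_{m\ge0}\zeta^mq^{m(m-1)}Z_m[f].$$

**Theorem 3.3.** *With $h(y)=f(y)(1-y^2)(1-qy^{-2})$, we have*
$$\Phi(\zeta)\,\Phi(q\zeta)=\det\big(1+\zeta\,\mathsf QT(h)\big).$$

*Proof.* Let $u=(y_1,1/y_1,\dots,y_m,1/y_m)$ and $\tilde f(y)=(1/y-y)f(y)$. Regrouping the factors gives
$$Z_m[f]=\frac1{m!}\oint\prod_j\frac{\tilde f(y_j)}2\prod_{a<b}\frac{u_a-u_b}{1-qu_au_b}.$$
We use Schur's Pfaffian and the summation formulas for Pfaffians, for which see [St]. First,
$$q^{m(m-1)}\prod_{a<b}\frac{u_a-u_b}{1-qu_au_b}=\operatorname{Pf}\Big[\frac{u_a-u_b}{1-qu_au_b}\Big],\qquad\frac{u-v}{1-quv}=\sum_{i,j\ge0}A_{ij}u^iv^j,$$
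where $A=S\mathsf Q-\mathsf QS^{\mathsf T}$ is trace class. The matrix $M=T(\tilde f)$ is antisymmetric. Minor summation, followed by de Bruijn's integration formula, gives
$$q^{m(m-1)}Z_m[f]=\sum_{|J|=2m}\operatorname{Pf}A_J\,\operatorname{Pf}(M^{\mathsf T})_J.$$
Therefore $\Phi(\zeta)^2=\det(1+\zeta AM)$.

Now put $A''=A+e_0e_1^{\mathsf T}$ and $A'=A''-e_1e_0^{\mathsf T}$. Thus $A''$ is $A$ with row $0$ erased, and $A'$ is $A$ with row and column $0$ erased. Since $A'=qSAS^{\mathsf T}$ and $S^{\mathsf T}MS=M$, we have $\det(1+\zeta A'M)=\Phi(q\zeta)^2$.

For small $\zeta$, the matrix $X=\zeta M(1+\zeta AM)^{-1}$ is antisymmetric. The formulas for perturbations of rank one and two give
$$\det(1+\zeta A''M)=\Phi(\zeta)^2(1+X_{10}),\qquad\det(1+\zeta A'M)=\Phi(\zeta)^2(1+X_{10})^2.$$
Hence $\det(1+\zeta A''M)=\Phi(\zeta)\Phi(q\zeta)$. The sign is fixed at $\zeta=0$, and both sides are entire.

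Finally, $A''=SS^{\mathsf T}A=S\,\mathsf Q\,T(1-qy^{-2})$. Move $S=T(y)$ to the right end by cyclicity. Since $1-qy^{-2}$ has no positive powers and $y$ has no negative powers,
$$T(1-qy^{-2})\,T(\tilde f)\,T(y)=T(h).\qquad∎$$

### 3.3. The determinant

**Lemma 3.4.** *If $h=\prod_i(1+a_iy)(1+b_i/y)$ with $|a_ib_j|<1$, then*
$$\det(1+\zeta\mathsf QT(h))=\frac{\Pi(a;b)}{(q;q)_\infty}\sum_{m\ge0}\zeta^mq^{m(m-1)/2}\,\mathsf P(m\mid a;b).$$

*Proof.* By the Andréief and Cauchy–Binet formulas, the coefficient of $\zeta^m$ on the left is
$$\frac1{m!}\oint\prod_jh(y_j)\det\Big[\frac1{1-qy_j/y_k}\Big].$$
The Cauchy determinant equals $q^{m(m-1)/2}(1-q)^{-m}\Delta(y)$. So the coefficient is $q^{m(m-1)/2}$ times
$$\Big\langle\prod_{i,j}(1+a_iy_j),\prod_{i,j}(1+b_iy_j)\Big\rangle=\sum_{\lambda_1\le m}\frac{P_\lambda(a)Q_\lambda(b)}{(q;q)_{m-\lambda_1}},$$
where we used (2.2). ∎

For a bounded sequence $\mathsf P(m)$, $m\in\mathbb Z$, and $\zeta>0$, define the discrete Gaussian average
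$$\mathcal S_q\mathsf P(\zeta)=\frac1{\vartheta_q(\zeta)}\sum_m\zeta^mq^{m(m-1)/2}\mathsf P(m),\qquad\vartheta_q(\zeta)=\sum_{m\in\mathbb Z}\zeta^mq^{m(m-1)/2}.$$
If $\mathsf P(m)\to1$ as $m\to\infty$, then $\mathcal S_q\mathsf P(\zeta)\to1$ as $\zeta\to\infty$. The triple product identity $\vartheta_q(\zeta)=(q;q)_\infty(-\zeta;q)_\infty(-q/\zeta;q)_\infty$ shows that
$$\vartheta_{q^2}(\zeta)\,\vartheta_{q^2}(q\zeta)=\mathrm{const}\cdot\vartheta_q(\zeta).\tag{3.1}$$

## 4. Flat data in two models

In this section we show that the integrals $Z_m[f]$ describe flat data for usual and for dual parameters.

### 4.1. The $q$-randomized RSK

Take $x_1,\dots,x_N\in(0,1)$, and run the field of §2.2 with $x'_j=x_{N+1-j}$. Along the antidiagonal staircase, put $\lambda^k=\lambda(k,N+1-k)$ and $\mu^k=\lambda(k,N-k)$. In particular, $\mu^0=\mu^N=\varnothing$. Define
$$\mathsf P^{\rm flat}(m)=\mathbb E\Bigg[\frac{\prod_{k=1}^N\mathsf e(m-\lambda^k_1)}{\prod_{k=1}^{N-1}\mathsf e(m-\mu^k_1)}\Bigg],\tag{4.1}$$
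where the ratio is $0$ if some $\lambda_1^k>m$. Since $\mu^k\subseteq\lambda^k$, the ratio lies in $[0,1]$. It tends to $1$ as $m\to\infty$.

**Proposition 4.1.** *Let $a=(x_1,\dots,x_N,1,-1)$ and $b=(x_1,\dots,x_N,q^{1/2},-q^{1/2})$. Then*
$$\mathcal S_{q^2}\mathsf P^{\rm flat}(\zeta)\cdot\mathcal S_{q^2}\mathsf P^{\rm flat}(q\zeta)=\mathcal S_q\mathsf P(\,\cdot\mid a;b)(\zeta).$$

*Proof.* On symmetric polynomials in $m$ variables, let $\mathsf U_x=M_{1+xy}$ and let $\mathsf D_x$ be its adjoint. By (2.2),
$$\mathsf D_xH_\lambda=\sum_\mu Q_{\lambda/\mu}(x)\frac{(q;q)_{m-\mu_1}}{(q;q)_{m-\lambda_1}}H_\mu .$$
Put $\mathsf T_k=\mathsf D_{x_k}\mathsf U_{x_k}$. Then $(\mathsf T_N\cdots\mathsf T_11)(0)$ is the sum of
$$\prod_{k=1}^N P_{\lambda^k/\mu^{k-1}}(x_k)\,Q_{\lambda^k/\mu^k}(x_k)\,\frac{(q;q)_{m-\mu_1^k}}{(q;q)_{m-\lambda_1^k}}$$
over staircases with all $\lambda_1^k\le m$. Exchanging the letters $P$ and $Q$ does not change this product, because the factors $\mathsf b$ telescope. Comparison with the path law of §2.2 gives
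$$\mathsf P^{\rm flat}(m)=(q;q)_\infty\prod_{i\le j}(x_ix_j;q)_\infty\cdot\frac{(\mathsf T_N\cdots\mathsf T_11)(0)}{(q;q)_m}.$$

By orthogonality, $\mathsf D_x\phi$ is obtained from $M_{1+x/y}\phi$ by discarding the $R_\kappa$ with $\kappa_m<0$. Only $\kappa_m=-1$ occurs, and such an $R_\kappa$ has the form $\psi\star y^{-1}$. So Corollary 3.2 applies with $\beta=0$. It shows that $\mathsf P^{\rm flat}(m)$ is a constant multiple of $Z_m[f]$, where $f=\prod_k(1+x_ky)(1+x_k/y)$.

Theorem 3.3, Lemma 3.4 and (3.1) now give the claim up to a constant factor. Letting $\zeta\to\infty$ shows that this factor is $1$. ∎

### 4.2. The stochastic six-vertex model

Fix $0<\beta<1$ and put $p=\frac{1-\beta^2}{1-q\beta^2}$.

**Definition 4.2.** Let $\mathsf h_0$ be the flat height function of §1.3. At step $k=1,2,\dots$, update all sites $x\equiv k\pmod2$ independently. A local minimum increases by $2$ with probability $p$, and a local maximum decreases by $2$ with probability $qp$. Call the result $\mathsf h_k$.

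This is the stochastic six-vertex model with alternating initial data, read along diagonals. Since the law of $\mathsf h_N$ is $2$-periodic, we look at $\mathsf h_N(N)$.

Let $\mathcal F_m$ be the space of symmetric holomorphic functions on $\{|y_j|<1/\beta\}^m$, with $\mathcal F_m=0$ for $m<0$. Put
$$g(y)=\frac{1-q\beta y}{1-\beta y},\qquad\bar g(y)=g(1/y)=s(y,\beta),\qquad\rho(y)=\frac{1-q}{1-\beta y},\qquad r(y)=\frac{(1-q)\beta}{y-\beta}.$$
Define four operators by
$$\mathsf U\phi=M_g\phi,\qquad\mathsf C\phi=\phi|_{y_m=\beta},\qquad\mathsf B\phi=(\mathsf U\phi)\star\rho,\qquad\mathsf D\phi=M_{\bar g}\phi-(\mathsf C\phi)\star r.$$
The poles of $\mathsf D\phi$ at $y_j=\beta$ cancel. Thus $\mathsf U$ and $\mathsf D$ preserve $\mathcal F_m$, while $\mathsf B$ raises $m$ by one and $\mathsf C$ lowers it by one.

**Lemma 4.3.** *We have*
$$p\,\mathsf{CU}=\mathsf{UC},\qquad p\,\mathsf{DB}=\mathsf{BD},$$
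$$p\,\mathsf{DU}=p\,\mathsf{UD}+(1-p)\mathsf{BC},\qquad p\,\mathsf{CB}=(1-qp)\mathsf{UD}+qp\,\mathsf{BC}.$$
*Moreover, $\mathsf D1=1$, $\mathsf C1=1$, $(\mathsf U\phi)(0)=\phi(0)$, and $(\mathsf B\phi)(0)=(1-q^m)\phi(0)$ for $\phi\in\mathcal F_{m-1}$.*

*Proof.* The first relation holds because $g(\beta)=1/p$. Put $c=\rho(\beta)$ and $\tilde\rho(y)=\rho(y)s(\beta,y)$. Note that $p\beta^2c=1-p$ and $pc=1-qp$. From the definitions,
$$\mathsf{UD}\phi=M_{g\bar g}\phi-(\mathsf{UC}\phi)\star(gr),\qquad
\mathsf{DU}\phi=M_{g\bar g}\phi-p^{-1}(\mathsf{UC}\phi)\star r,$$
$$\mathsf{CB}\phi=cM_{g\bar g}\phi+p^{-1}(\mathsf{UC}\phi)\star\tilde\rho .$$
The third and fourth relations follow from the one-variable identities
$$(g-p^{-1})r=\beta^2c\rho,\qquad p^{-1}\tilde\rho+cgr=q\rho.$$
For the second relation, compute
$$\mathsf{DB}\phi=(M_{g\bar g}\phi)\star(\bar g\rho-cr)-p^{-1}(\mathsf{UC}\phi)\star\tilde\rho\star r,$$
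$$\mathsf{BD}\phi=(M_{g\bar g}\phi)\star\rho-(\mathsf{UC}\phi)\star(gr)\star\rho.$$
We have $\bar g\rho-cr=p^{-1}\rho$, so it remains to check that $\tilde\rho\star r=(gr)\star\rho$. After common factors are removed, this reads
$$(qy-\beta)\star(1-\beta y)=(1-q\beta y)\star(y-\beta).$$
It follows from $1\star y=q\,(y\star1)$.

For the last assertions, use the partial fraction expansion
$$\prod_js(y_j,z)=1+\sum_j\frac{(1-q)z}{y_j-z}\prod_{k\ne j}s(y_k,y_j).$$
At $z=\beta$ it gives $\mathsf D1=1$. At $z=\infty$ it gives $(1-q)(1\star1)=1-q^m$ in $m$ variables, which yields the value of $\mathsf B\phi$ at $0$. ∎

**Proposition 4.4.** *Let $\mathsf P^{\rm 6v}(m)=\mathbb E\,\mathsf e\big(m-\frac{N-\mathsf h_N(N)}2\big)$. For $m\ge0$,*
$$\mathsf P^{\rm 6v}(m)=(q;q)_\infty\,p^{N(N+1)/2}\,Z_m[f],\qquad f=\frac{(g\bar g)^N}{(1-\beta y)(1-\beta/y)}.$$

*Proof.* Read a word in the four operators from right to left as a height function. The letters $\mathsf U,\mathsf C$ are increments $-1$, and $\mathsf B,\mathsf D$ are increments $+1$. Then $(\mathsf{DU})^N$ is $\mathsf h_0$ on $[0,2N]$.

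Each relation of Lemma 4.3 moves a letter from $\{\mathsf D,\mathsf C\}$ to the right past a letter from $\{\mathsf U,\mathsf B\}$. Its right side is exactly the law of an update at the site between these two letters. For $k=1,\dots,N$, apply the relations at the sites $k,k+2,\dots,2N-k$. These are all the updates on which $\mathsf h_N(N)$ depends.

After these $N(N+1)/2$ moves, the $N$ letters from $\{\mathsf D,\mathsf C\}$ act first. Among them, $n=(N-\mathsf h_N(N))/2$ are equal to $\mathsf C$. They send $1\in\mathcal F_m$ to $1\in\mathcal F_{m-n}$, which is zero if $m<n$. The remaining letters preserve the functional $\phi\mapsto\phi(0)/(q;q)_k$ on $\mathcal F_k$. Hence
$$p^{N(N+1)/2}\,\frac{((\mathsf{DU})^N1)(0)}{(q;q)_m}=\frac{\mathbb E\,\mathsf e(m-n)}{(q;q)_\infty}.$$
Now apply Corollary 3.2 with $\mathsf T_i=\mathsf{DU}$ and $f_i=g\bar g$. ∎

## 5. Fredholm determinants

In this section we put the determinant of Theorem 3.3 into a form that survives the limit to ASEP.

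### 5.1. Normalization

**Lemma 5.1.** *Let $h=h_+h_-$, where $h_+$ is holomorphic and zero-free near $\{|y|\le\varrho\}$, $h_-$ is holomorphic and zero-free near $\{|y|\ge\varrho\}$, and $h_+(0)=h_-(\infty)=1$. Put*
$$E(y)=\prod_{k\ge0}\frac{h_+(q^ky)}{h_-(q^{-k}y)},\qquad
\tilde K_\zeta(i,j)=\sum_{n\in\mathbb Z}\frac{E_{n-i}\,(1/E)_{j-n}}{1+\zeta q^{-n}},\quad i,j\ge1,$$
*with Laurent coefficients taken on $|y|=\varrho$. Then for $\zeta>0$,*
$$\det(1+\zeta\mathsf QT(h))=\mathrm{const}\cdot\vartheta_q(\zeta)\det(1-\tilde K_\zeta),$$
*and $\det(1-\tilde K_\zeta)\to1$ as $\zeta\to\infty$.*

*Proof.* Conjugating by diagonal matrices, we may assume $\varrho=1$. Let functions of $y$ act on $\ell^2(\mathbb Z)$ by their Laurent matrices. Let $\mathsf p$ be the projection onto indices $n\ge0$, and let $\sigma=\operatorname{diag}\big((1+\zeta q^n)^{-1}\big)$. Then
$$\det(1-\tilde K_\zeta)=\det\big(1-(1-\mathsf p)E\sigma E^{-1}\big).$$
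The operator $(1-\mathsf p)E\sigma$ is trace class, and it tends to $0$ in trace norm as $\zeta\to\infty$. This proves the last claim.

For $\phi$ holomorphic near the annulus $q\le|y|\le1$, put $\tilde\phi(y)=\phi(qy)$ and $\mathcal N[\phi]=\phi\sigma+\tilde\phi(1-\sigma)$. Comparing matrix entries gives
$$\sigma\mathcal N[\phi]=\phi\sigma,\qquad(1-\sigma)\mathcal N[\phi]=\tilde\phi(1-\sigma).$$
In particular, $\mathcal N$ is an algebra homomorphism. Take $G=h_-E$, so that $\tilde G=E/h_+$. This function has a holomorphic logarithm on the annulus. Write $\mathcal N=\mathcal N[G]=e^L$, where $L=\mathcal N[\log G]$.

Let $Y=h_+^{-1}\mathsf p\,h_-^{-1}\sigma+1-\sigma$. The two relations above give
$$1-(1-\mathsf p)E\sigma E^{-1}=h_+Y\mathcal NE^{-1}.$$
With respect to the splitting into $n\ge0$ and $n<0$, we have $h_+^{-1}\mathsf p\,h_-^{-1}=T(h)^{-1}\oplus0$. So $Y=Y_0Y_1$, where
$$Y_0=T(h)^{-1}\oplus1,\qquad Y_1=(1+\zeta T(h)\mathsf Q)\sigma\oplus(1-\sigma).$$
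Here $Y_1-1$ is trace class, and
$$\det Y_1=\frac{\det(1+\zeta\mathsf QT(h))}{(-\zeta;q)_\infty(-q/\zeta;q)_\infty}.$$
It follows that $\det(1-\tilde K_\zeta)=\det Y_1\cdot\det(\mathcal NV)$, where $V=E^{-1}h_+Y_0$ is invertible and does not depend on $\zeta$.

Finally, $\zeta\partial_\zeta\mathcal N=(\tilde G-G)\sigma(1-\sigma)=[\mathcal N,\sigma]$. Therefore
$$\zeta\partial_\zeta\log\det(\mathcal NV)=\operatorname{Tr}\big(e^{-L}[e^L,\sigma]\big)=\operatorname{Tr}[L,\sigma]=0,$$
because $[L,\sigma]$ is trace class with zero diagonal. So $\det(\mathcal NV)$ is a nonzero constant. ∎

### 5.2. The six-vertex formula

**Theorem 5.2.** *Let $\mathcal G_N(\zeta)=\mathbb E\,\Xi_\zeta(\mathsf h_N(N))$. Then $\mathcal G_N(\zeta)\mathcal G_N(q\zeta)=\det(1-K_\zeta)$, where $K_\zeta$ is given by (1.2) with $x=N$ and with $F$ replaced by*
$$F_N(y)=\Big(\frac{\beta-y}{1-\beta y}\Big)^N\frac{(y^2;q^2)_\infty\,(\beta/y;q)_\infty}{(\beta y;q)_\infty\,(q/y^2;q^2)_\infty}.$$

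*Proof.* The substitution $\ell=2m-N$ shows that $\mathcal G_N(\zeta)=\mathcal S_{q^2}\mathsf P^{\rm 6v}(q^{-N}\zeta)$. Combine Proposition 4.4 and Theorem 3.3 with Lemma 5.1, taking
$$h_+=g^N\,\frac{1-y^2}{1-\beta y},\qquad h_-=\bar g^N\,\frac{1-qy^{-2}}{1-\beta/y},\qquad\max(\beta,q^{1/2})<\varrho<1.$$
By (3.1) we get $\mathcal G_N(\zeta)\mathcal G_N(q\zeta)=\det(1-\tilde K_{q^{-N}\zeta})$. The constant is fixed by letting $\zeta\to\infty$.

Here $E=(-y)^{-N}F_N$. Shifting $n$ by $N$ replaces $E$ by $F_N$ and $q^{-N}\zeta$ by $\zeta$. The Laurent coefficients of $F_N$ on $|y|=\varrho$ are $\mathsf f(k)$.

For the coefficients of $1/F_N$, move the contour from $|w|=\varrho$ to $|w|=R$. We cross only the simple poles $w=\pm1$. With $\gamma=\frac{(q;q^2)_\infty}{2(q^2;q^2)_\infty}$, the residues of $w^{-k-1}/F_N(w)$ there are $-(-1)^N\gamma$ and $-(-1)^k\gamma$. Hence these coefficients are $\mathsf g(k)$. ∎

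### 5.3. Proof of Theorem 1.3

Let $\beta\nearrow1$ and $N\to\infty$, with $N\equiv x\pmod 2$ and $Np\to2t$. Each site is updated once in two steps, so its Bernoulli clocks converge to Poisson clocks of rates $1$ and $q$. In the graphical construction, $\mathsf h(t,x)$ almost surely depends on finitely many clocks. Hence $\mathsf h_N(N)\to\mathsf h(t,x)$ in distribution (cf. [A]), and $\mathcal G_N\to\mathcal G$.

We have $N(1-\beta)\to(1-q)t$. Thus $F_N\to F$ uniformly on $|z|=r$, and $1/F_N\to1/F$ uniformly on $|w|=R$. Choose the radii so that $qR<r$. Uniformly in $N$,
$$|\mathsf f(k)|\le Cr^{-k},\qquad|\mathsf g(k)|\le C(R^{-k}+1),$$
and so $|K_\zeta(i,j)|\le C'r^i$. By Hadamard's bound, the Fredholm series converge by dominated convergence. This proves the first formula. The second follows by telescoping, since $\mathcal G>0$ and $\mathcal G(\infty)=1$.

Finally, let $\chi$ be independent of $\mathsf h$, with distribution function $\mathsf e$. Multiplying $\mathcal G$ by the denominator of $\Xi_\zeta$ gives a Laurent series in $\zeta^{1/2}$. Its coefficients determine $\mathbb P(2\chi-\mathsf h(t,x)\le\ell)$ for all $\ell\equiv x\pmod2$. The characteristic function $(q;q)_\infty/(qe^{\mathbf i\theta};q)_\infty$ of $\chi$ has no zeros, so the law of $\mathsf h(t,x)$ is determined. ∎

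## 6. Polymer limits

In this section we send $q=e^{-\epsilon}\nearrow1$ in Proposition 4.1. Its right side involves the negative parameters $-1$ and $-q^{1/2}$, so (2.3) does not apply to it directly. We first show that these parameters contribute only a factor of $4$.

### 6.1. A residue expansion

**Lemma 6.1.** *Let $a,b\in(\mathbb C\setminus\{0\})^r$ with $|a_ib_j|<1$. Put $c=(a_1,\dots,a_r,b_1^{-1},\dots,b_r^{-1})$, and assume that $c_i/c_l\notin q^{\mathbb Z}$ for $i\ne l$. For $I\subset\{1,\dots,2r\}$ with $|I|=r$, put*
$$c_I=\prod_{i\in I}c_i,\qquad C_I=\prod_{i\in I,\ l\notin I}\frac1{(c_i/c_l;q)_\infty},$$
$$t_I(k)=\prod_{\substack{i,j\in I\\ i\ne j}}\frac1{(c_i/c_j;q)_{k_j-k_i}}\ \prod_{i\in I}\prod_{l=1}^{2r}\frac1{(q^{-k_i}c_i/c_l;q)_{k_i}} .$$
*With $I_0=\{1,\dots,r\}$, we have for $m\ge0$*
$$\mathsf P(m\mid a;b)=\sum_I\Big(\frac{c_{I_0}}{c_I}\Big)^m\frac{C_I}{C_{I_0}}\sum_{k\in\mathbb Z_{\ge0}^I}q^{m|k|}\,t_I(k).\tag{6.1}$$

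*Proof.* Put $d_\lambda=\prod_{i<r}(q;q)_{\lambda_i-\lambda_{i+1}}$. The torus orthogonality of $q$-Whittaker polynomials [M, VI.9] states that
$$\frac1{r!}\oint P_\lambda(z)P_\mu(1/z)\prod_{i\ne j}(z_i/z_j;q)_\infty=\mathbf 1_{\lambda=\mu}\,(q;q)_\infty^{1-r}d_\lambda.$$
Reindexing the Cauchy identity by $\lambda\mapsto(m-\lambda_r,\dots,m-\lambda_1)$ gives
$$\prod_j(a_j/z_j)^m\,\Pi(1/a;z)=\sum_{\lambda_1\le m}\frac{P_\lambda(a)P_\lambda(1/z)}{(q;q)_{m-\lambda_1}\,d_\lambda},$$
where $\lambda$ may have negative parts. Pairing this with $\Pi(z;b)$ on a small torus, we obtain
$$\Pi(a;b)\,\mathsf P(m\mid a;b)=\frac{(q;q)_\infty^r}{r!}\oint\prod_j\Big(\frac{a_j}{z_j}\Big)^m\,\frac{\prod_{i\ne j}(z_i/z_j;q)_\infty}{\prod_{j,l}(z_j/c_l;q)_\infty}.$$

Expand the contours to infinity along circles that avoid the poles. Put $\ell_j=\log(2+|z_j|)$. The numerator is at most $\exp(\frac r{2\epsilon}\sum\ell_j^2+O(\sum\ell_j))$, and the denominator is at least $\exp(\frac{r}{\epsilon}\sum\ell_j^2-O(\sum\ell_j))$. The same bounds hold after residues are taken in some of the variables. So the remainders vanish.

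The poles are at $z_j=c_iq^{-k_i}$, and two variables attached to the same $c_i$ give zero. Summing the residues and using $C_{I_0}=\Pi(a;b)$ gives (6.1). ∎

### 6.2. Removing the negative parameters

Let $n=N+1\ge2$ and $x_i=q^{\alpha_i}$, and take $a,b$ as in Proposition 4.1. Put
$$(\gamma_1,\dots,\gamma_{2n})=(\alpha_1,\dots,\alpha_N,0,-\alpha_1,\dots,-\alpha_N,-\tfrac12).$$
We call $\alpha$ *generic* if $\gamma_i-\gamma_l\notin\mathbb Z$ for $i\ne l$. Let $Z^\square=W\,Z_N^{\rm Br}$, where $W\sim\mathrm{Gamma}^{-1}(\frac12)$ is independent of $Z_N^{\rm Br}$.

**Lemma 6.2.** *For generic $\alpha$ there are $C_1,v_0>0$ such that the following hold as $\epsilon\to0$.*

*(a) $|\mathsf P(m\mid a;b)|\le e^{C_1/\epsilon}$ for all $m$.*

*(b) If $q^m\epsilon^{-2n}\to v\in(0,v_0]$, then $\mathsf P(m\mid a;b)\to\mathbb E\,e^{-vZ^\square/4}$.*

*Proof.* (a) Since $P_\lambda$ and $Q_\lambda$ have nonnegative coefficients, $|\mathsf P(m\mid a;b)|\le\Pi(|a|;|b|)/|\Pi(a;b)|$. This is a product of a fixed number of factors, each of size $e^{O(1/\epsilon)}$.

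(b) Let $a^+,b^+$ be the lists without their negative entries. They describe an $n\times n$ polymer. Since $P_\lambda$ and $Q_\lambda$ are symmetric, we may place the parameters $1$ and $q^{1/2}$ first. The partition function is then $Z^\square$, and (2.3), (2.4) give
$$\mathsf P(m\mid a^+;b^+)\to\mathbb E\,e^{-vZ^\square}.\tag{6.2}$$
We compare the expansions (6.1) for the two pairs of lists. For $(a^+,b^+)$ the points are $c_i=q^{\gamma_i}$. For $(a,b)$ there are two more: $c_*=-1$, whose index belongs to $I_0$, and $c_\circ=-q^{-1/2}$, whose index does not.

**Step 1. Domination.** We use the identities
$$\frac1{(x;q)_d(1/x;q)_{-d}}=\frac{1-q^dx}{1-x}(-x)^{-d}q^{-d(d+1)/2},\qquad
\frac1{(q^{-k}x;q)_k}=\frac{(-x)^{-k}q^{k(k+1)/2}}{(q/x;q)_k},$$
where $x$ is a ratio of two of the points. By genericity, the first expression is at most $C^{|d|+1}q^{-d^2/2}$ in absolute value. The second is at most $C^kq^{k^2/2}\epsilon^{-k}$ if $x>0$, and at most $C^kq^{k^2/2}$ if $x<0$.

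Since $\sum_{i<j}(k_i-k_j)^2\le r\sum k_i^2$, the Gaussian factors have product at most $1$. A positive point has $2n$ positive ratios, and a negative point has two. Hence, in both expansions,
$$|q^{m|k|}t_I(k)|\le C_2^{|k|+1}(q^m\epsilon^{-2n})^{|k|}\,\epsilon^{(2n-2)|k|_-},$$
where $|k|_-$ is the sum of the $k_i$ over the negative points. Take $v_0=1/(2C_2)$. Then the sums over $k$ are bounded, and their limits can be taken termwise. The terms with $|k|_->0$ disappear.

**Step 2. The positive lists.** For fixed $\theta$,
$$\frac1{(q^\theta;q)_\infty}\sim\frac{\Gamma(\theta)\,\epsilon^{\theta-1}}{(q;q)_\infty}\quad(\theta\notin\mathbb Z_{\le0}),\qquad\frac1{(-q^\theta;q)_\infty}\sim\frac{2^\theta}{(-1;q)_\infty}.\tag{6.3}$$
Put $\gamma_I=\sum_{i\in I}\gamma_i$. By (6.3), the term $(I,k)$ in the expansion for $(a^+,b^+)$ converges to $\tau_{I,k}\,v^{\gamma_{I_0}-\gamma_I+|k|}$, where $\tau_{I,k}$ does not depend on $v$. By (6.2), these limits sum to $\mathbb E\,e^{-vZ^\square}$.

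**Step 3. The full lists.** There are three kinds of index sets.

- The set is $I\cup\{*\}$, with $I$ as in Step 2. By (6.3), the additional factors in the ratio of the $C$'s tend to $4^{\gamma_I-\gamma_{I_0}}$. For $k_*=0$, the additional factors in $t_I(k)$ tend to $4^{-|k|}$. So the limit is the term of Step 2 with $v$ replaced by $v/4$.
- The set is $I\cup\{\circ\}$. Compared with the previous case, the prefactor acquires $q^{m/2}=O(\epsilon^n)$ and $(q^{1/2};q)_\infty/(q^{-1/2};q)_\infty=O(\epsilon^{-1})$, up to bounded factors. The contribution vanishes because $n\ge2$.
- The set contains both negative points or neither. Then $C_I$ involves $n^2-1$ positive ratios and $2n+2$ negative ones. For $C_{I_0}$ these numbers are $n^2+1$ and $2n$. By (6.3), the prefactor is at most $\epsilon^{-O(1)}(q;q)_\infty^2$, which tends to $0$.

Only the first kind survives, and its total is $\mathbb E\,e^{-vZ^\square/4}$. ∎

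### 6.3. Proof of Theorem 1.2

Both laws depend continuously on $\alpha$, so we may assume that $\alpha$ is generic. Fix $u>0$ and put $\zeta=(u\epsilon^n)^{-2}$ in Proposition 4.1.

On the left, the Gaussian weights have width of order $\epsilon^{-1/2}$. They concentrate on those $m$ for which $q^m\epsilon^{-n}\to u$. For such $m$, (2.3) gives
$$q^{m-\lambda_1^k}/\epsilon\to u\,Z(k,N+1-k),\qquad q^{m-\mu_1^k}/\epsilon\to0.$$
By (2.4) and bounded convergence in (4.1), each factor on the left tends to $\mathbb E\,e^{-uZ^{\rm flat}_N}$.

On the right, the weights are proportional to $q^{(m-m_1)^2/2}$, where $q^{m_1}\epsilon^{-2n}\to u^2$. Choose $L$ with $L^2>3C_1$. By Lemma 6.2(a), the range $|m-m_1|>L/\epsilon$ contributes $o(1)$. Suppose that $u^2e^L<v_0$. Then Lemma 6.2(b) applies along every convergent subsequence in the remaining range, so the summands there are uniformly bounded. The right side therefore tends to $\mathbb E\,e^{-u^2Z^\square/4}$.

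For $W\sim\mathrm{Gamma}^{-1}(\frac12)$ we have $\mathbb E\,e^{-vW}=e^{-2\sqrt v}$. Thus, for all small $u>0$,
$$\mathbb E\,e^{-u(Z+Z')}=\mathbb E\,e^{-u^2Z^\square/4}=\mathbb E\exp\Big(-u\sqrt{Z_N^{\rm Br}}\Big).$$
A Laplace transform is determined by its values on an interval, so the theorem follows. ∎

### 6.4. Proof of Theorem 1.1

Let $X$ be a simple random walk started at $0$, with expectation $\mathbf E^X$. We use the intermediate disorder limit in the following form.

**Proposition 6.3** ([AKQ], [CSZ, Theorem 2.3]). *As $\delta\to0$, let $\omega(k,x)$ be i.i.d. with mean $1$, variance $\delta/2$, and $\mathbb E(\omega-1)^4=O(\delta^2)$. Let $n\delta^2\to T$. Let $\varphi_\delta:\mathbb Z\to\mathbb R$ be deterministic and uniformly bounded, with $\varphi_\delta(\lfloor x/\delta\rfloor)\to\varphi(x)$ locally uniformly for a continuous $\varphi$. Then*
$$\mathbf E^X\Big[\varphi_\delta(X_n)\prod_{k<n}\omega(k,X_k)\Big]$$
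*converges in distribution to the value at $(T,0)$ of the solution of the stochastic heat equation with initial data $\varphi$.*

The case $\varphi\equiv1$ is treated in [AKQ], and the criterion of [CSZ] covers triangular arrays of weights. A general $\varphi$ multiplies each chaos kernel by a bounded factor that converges pointwise, so the same criterion applies.

Take all $\alpha_i=\alpha=1+1/\delta$ and $N=\lfloor t/\delta^2\rfloor$. For $W\sim\mathrm{Gamma}^{-1}(2\alpha)$, the variable $\omega=(2\alpha-1)W$ satisfies the assumptions of Proposition 6.3. Put $\eta=\alpha-\frac12$. Then
$$2\eta^NZ_N^{\rm flat}=\mathbf E^X\prod_{k<N}\omega(k,X_k)\longrightarrow\mathcal Z(t,0)\quad\text{in distribution}.\tag{6.4}$$

For $Z_N^{\rm Br}$, follow the path backwards from $(N,N)$ until it reaches an axis. This happens at time $\tau=\min\{k:|X_k|=2N-k\}$. Put $\varphi_\delta(0)=1$, and for $x>0$ put
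$$\varphi_\delta(x)=\prod_{i\le x}\eta W_{i0},\qquad\varphi_\delta(-x)=\prod_{j\le x}\eta W_{0j}.$$
Then
$$\eta^{2N}Z_N^{\rm Br}=Y(\tau),\qquad\text{where}\quad Y(s)=\mathbf E^X\Big[\varphi_\delta(X_s)\prod_{k<s}\omega(k,X_k)\Big],$$
and the weights are extended independently to the whole lattice.

The variables $\eta W_{i0}$ and $\eta W_{0j}$ have means $1$ and $1+\delta/2$, and variances $\delta+O(\delta^2)$. By Donsker's theorem, $\varphi_\delta(\lfloor\cdot/\delta\rfloor)$ converges in distribution, locally uniformly, to $\mathcal Z^{\rm Br}(0,\cdot)$. Also, $\mathbb E\varphi_\delta(x)^4\le e^{C\delta|x|}$. It follows that $\mathbb E[\varphi_\delta(x)\varphi_\delta(x')]$ converges locally uniformly to a continuous function of $(\delta x,\delta x')$.

**Step 1. Replacing $\tau$ by $2N$.** Let $X'$ be an independent walk with stopping time $\tau'$, and let $\mathcal L(s)=\#\{k<s:X_k=X'_k\}$. Put
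$$\Gamma(s,s')=(1+\delta/2)^{\mathcal L(s\wedge s')}\,\mathbb E\big[\varphi_\delta(X_s)\varphi_\delta(X'_{s'})\big],$$
where the expectation is over $\varphi_\delta$ only. Then
$$\mathbb E\big(Y(\tau)-Y(2N)\big)^2=\mathbf E^{X,X'}\big[\Gamma(\tau,\tau')-2\Gamma(\tau,2N)+\Gamma(2N,2N)\big].$$
We have $2N-\tau=|X_\tau|=O(1/\delta)$ in probability. Hence $\delta(X_\tau-X_{2N})\to0$ in probability. The expected number of meetings of the two walks in the last $L/\delta$ steps is $O(L)$. So $\delta(\mathcal L(2N)-\mathcal L(\tau\wedge\tau'))\to0$ in probability as well.

The bracket therefore tends to $0$ in probability. It is uniformly integrable, because $\delta\mathcal L(2N)$ and $\delta\max_{k\le2N}|X_k|$ have bounded exponential moments of every order. Thus $Y(\tau)-Y(2N)\to0$ in $L^2$.

**Step 2. Convergence of $Y(2N)$.** Replace $\varphi_\delta$ by $\min(\varphi_\delta,M)$. The same second moment formula, together with $(\varphi_\delta-M)_+^2\le\varphi_\delta^4/M^2$, bounds the mean square error by $C/M^2$ uniformly in $\delta$. The corresponding error for the stochastic heat equation also vanishes as $M\to\infty$.

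For the truncated data, use a Skorokhod coupling and apply Proposition 6.3 conditionally on $\varphi_\delta$. We conclude that
$$\eta^{2N}Z_N^{\rm Br}\longrightarrow\mathcal Z^{\rm Br}(2t,0)\quad\text{in distribution}.\tag{6.5}$$

Multiply the identity of Theorem 1.2 by $\eta^{2N}$ and apply (6.4) and (6.5). This gives Theorem 1.1. ∎
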